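\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{microtype}
\calclayout

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\bd}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question}{Question}
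\numberwithin{equation}{section}

\begin{document}

\title[Exceptional Fibres of Knot Surgeries]{Exceptional Fibres of Knot Surgeries Bounding Negative Definite Plumbings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if a positive surgery on a knot in $S^3$ is a Seifert fibred space bounding a negative definite plumbing, then it has at most four exceptional fibres. This bound is sharp. We also bound the number of lens space summands that surgery on a link with definite linking matrix can produce. The proofs close up the trace of the surgery with a plumbing, and use an $S^1$-equivariant moduli space to restrict the coordinates of the plumbing spheres in Donaldson's diagonal basis.
\end{abstract}

\maketitle

\section{Introduction}

Anvari and Hambleton \cite{AH16,AH21} proved that the standard cyclic actions on a Brieskorn sphere do not extend smoothly over a contractible $4$-manifold. They close up the $4$-manifold with the equivariant plumbing, and show that an equivariant moduli space restricts the way in which the plumbing spheres can be written in a diagonal basis. A small configuration of spheres then violates the restriction. In this paper we use a similar closed plumbing to study a long-standing problem in Dehn surgery: \emph{how many exceptional fibres can a Seifert fibred surgery on a knot in $S^3$ have?}

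\smallskip
Surgeries on torus knots have at most three (Moser \cite{Moser}), and connected sums of two torus knots give examples with four (Kalliongis and Tsau \cite{KT}). Many other Seifert fibred surgeries have been constructed (see \cite{DMM}), none with five, and four is expected to be the maximum. For integral homology spheres, Zajaczkowski \cite{Zaj} proved the bound four for knots of genus one, and in general a bound that grows linearly with the genus. We know of no bound in the literature that is independent of the knot.

A Seifert fibred rational homology sphere over $S^2$ is \emph{negatively oriented} if its Euler number is negative, or equivalently if it bounds a negative definite star-shaped plumbing. Otherwise it is \emph{positively oriented}. For example, the Brieskorn spheres are negatively oriented as links of singularities. After mirroring the knot, a non-zero surgery slope may be assumed positive, so the problem has two cases. Our main result solves one of them.

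\begin{thma}
Let $K\subset S^3$ be a knot and let $r>0$. If $S^3_r(K)$ is a negatively oriented Seifert fibred space over $S^2$, then it has at most four exceptional fibres. If $r=1$, it has at most three.
\end{thma}

Both bounds are attained (see Example \ref{ex:sharp}). For a large class of knots the other orientation cannot occur. Write $\Delta_K(t)=a_0+\sum_{i>0}a_i(t^i+t^{-i})$ with $\Delta_K(1)=1$, and let $t_i(K)=\sum_{j\geq 1}ja_{i+j}$, for $i\geq 0$, be the torsion coefficients.

\begin{corollary}\label{cor:main}
Suppose that some $t_i(K)$ is negative, or that $\deg\Delta_K<g(K)$. Then every non-zero surgery on $K$ that is Seifert fibred over $S^2$ has at most four exceptional fibres. In particular this holds for every non-trivial knot with $\Delta_K''(1)\leq 0$.
\end{corollary}

\begin{remark}
We do not solve the whole problem. Positively oriented surgeries with $r>0$, and surgeries with $r=0$, lead to an indefinite closed $4$-manifold, where our argument does not apply. We also do not consider the base $\mathbb RP^2$.
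\end{remark}

The same method applies to reducible surgeries. Howie \cite{Howie} proved that a free product of three non-trivial cyclic groups is not the normal closure of one element. Hence surgery on a knot produces at most two lens space summands. The conjectured extension of his theorem to more factors would give at most $2k$ summands for a link with $k$ components. We obtain a linear bound for definite links, and the predicted bound when $k=2$.

\begin{thmb}
Suppose that integral surgery on a $k$-component link in $S^3$ with definite linking matrix is a connected sum of $n\geq1$ lens spaces, none of them $S^3$. Then $n\leq 3k-1$. If $k=2$, then $n\leq 4$.
\end{thmb}

\begin{remark}
The first homology gives no bound on $n$ when the orders of the lens spaces are pairwise coprime. Daemi, Liu and Miller Eismeier \cite{DLM} have recently obtained lower bounds for Dehn surgery numbers from instanton homology, with no definiteness assumption. As they explain in \cite[Remark 4]{DLM}, their invariant gives no non-trivial bound for Seifert fibred spaces.
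\end{remark}

\medskip
The paper is organized as follows. Gluing the trace of the surgery to the plumbing gives a closed negative definite $4$-manifold, and collapsing the legs of the plumbing gives an orbifold $Z$. Section \ref{sec:back} computes the index of an operator on line-bundle-valued $1$-forms over $Z$. In Section \ref{sec:moduli} we use this operator to define a moduli space with a circle action. It is compact because $Z$ has no $1$-handles, and a link of its fixed point cannot bound. The outcome is Theorem \ref{thm:spheres}: if $w$ is a sum of plumbing spheres, consisting of a connected piece of each leg, then its coordinates $w_e$ in a diagonal basis satisfy
\[
\sum_e\lfloor w_e^2/4\rfloor\leq b_2(Z).
\]
In Section \ref{sec:lattice} we show that five legs always violate this inequality when $b_2(Z)=2$. Theorem A is proved in Section \ref{sec:proof}, and Theorem B in Section \ref{sec:lens}.

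\begin{remark}
The closed plumbing and the constraint on its spheres play the same roles here as in \cite{AH21}. However, no group acts on the trace of a surgery, so the moduli space must be a different one. The cyclic groups now enter as isotropy groups of an orbifold, as in Fintushel and Stern \cite{FS}. Our equations are an $SO(2,1)$ form of the Kapustin--Witten equations \cite{KW} at an extreme value of the parameter. They can also be viewed as Seiberg--Witten equations with two spinors. Such equations generally have non-compact moduli spaces (see Taubes \cite{Taubes}, Haydys and Walpuski \cite{HW}), and we avoid this by means of Witten's deformation \cite{Witten}. The use of Donaldson's theorem to study surgeries follows Greene \cite{Greene} and, for Seifert fibred spaces, Issa and McCoy \cite{IM}.
\end{remark}

\section{Background}\label{sec:back}

All our orbifolds are compact, connected, oriented and $4$-dimensional, with isolated singular points and cyclic isotropy groups. The Betti numbers, the Euler characteristic $\chi$ and the signature $\sigma$ are those of the underlying space. We write $Z^0$ for the complement of the singular points of $Z$. A \emph{Morse function} on $Z$ is a smooth function whose lifts to the orbifold charts have non-degenerate critical points. We will use the following standard facts.

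\begin{enumerate}
\item Each singular point $x$ is, with its orientation, a complex cyclic quotient singularity. Its minimal resolution is a linear plumbing $P_x$ on a chain of spheres of square $\leq-2$. Resolving every singular point gives a smooth manifold $\wh Z$ with $b^+(\wh Z)=b^+(Z)$.

\item Let $Y$ be Seifert fibred over $S^2$ with $n$ exceptional fibres. The mapping cylinder $C$ of the fibration is an orbifold disk bundle with $n$ singular points, which we orient so that $\bd C=Y$. The square of the zero section is the Euler number of $Y$. The resolution of $C$ is the equivariant star-shaped plumbing $M(\Gamma)$, and the $P_x$ are its legs (see \cite{Orlik}).

\item Let $L$ be a Hermitian orbifold line bundle over a closed orbifold $Z$, with a unitary connection $A$. Let $i^\pm(Z,L)$ be the complex index of
\[
d_A^*\oplus d_A^\pm\colon\Omega^1(L)\to\Omega^0(L)\oplus\Omega^\pm(L).
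\]
Kawasaki's index theorem \cite{Kawasaki} gives
\begin{equation}\label{eq:kawasaki}
i^\pm(Z,L)=\mp c_1(L)^2-\tfrac12\bigl(\chi(Z)\pm\sigma(Z)\bigr)+\sum_x\varepsilon_x^\pm,
\end{equation}
where $\varepsilon^\pm_x$ depends only on the isotropy representations on the oriented tangent space and on the fibre $L_x$. The sum of the two indices is minus the index of the twisted de Rham complex. Hence
\begin{equation}\label{eq:sum}
i^+(Z,L)+i^-(Z,L)=\nu(L)-\chi(Z),
\end{equation}
where $\nu(L)$ is the number of singular points at which $L_x$ is a non-trivial representation.

\item Suppose that $Z$ is a complex orbifold surface and that $L$ is holomorphic, with sheaf of sections $\cL$. The symbol of $d_A^*\oplus d_A^+$ splits into those of the $\bar\bd$- and $\bd$-complexes, so that
\begin{equation}\label{eq:RR}
i^+(Z,L)=-\chi(Z,\cL)-\chi(Z,\cL^\vee).
\end{equation}
\end{enumerate}

We need an estimate for the change in the index under resolution. A line bundle $\wh L$ over $\wh Z$ determines an orbifold line bundle $L$ over $Z$ that agrees with it away from the singular points.

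\begin{lemma}\label{lem:local}
We have
\[
i^+(\wh Z,\wh L)-i^+(Z,L)+\nu(L)=\sum_x c_x,
\]
where $c_x\geq|\la c_1(\wh L),[D]\ra|$ for every connected union $D$ of spheres of the chain in $P_x$.
\end{lemma}

\begin{proof}
Over $\bQ$, the cohomology $H^2(\wh Z)$ is the orthogonal sum of $H^2(Z)$ and the groups $H^2(P_x)$. By \eqref{eq:kawasaki}, the difference $i^+(\wh Z,\wh L)-i^+(Z,L)$ is therefore a sum of terms $\delta_x$. Each of them depends only on the type of the singularity and on the degrees of $\wh L$ on the spheres of $P_x$. Put $c_x=\delta_x+1$ if $L_x$ is non-trivial, and $c_x=\delta_x$ otherwise.

We may compute $\delta_x$ in any model. Take a projective toric surface $V$ whose only singular point $x$ has the given type, with minimal resolution $\pi\colon\wh V\to V$. Torus-invariant divisors realize all degrees on the exceptional curves, so there is an invertible sheaf $M$ on $\wh V$ with the given ones. Let $\cL_\pm$ be the reflexive hull of $\pi_*M^{\pm1}$. These are the sheaves of sections of the corresponding orbifold line bundle and of its dual. By \eqref{eq:RR} and the Leray spectral sequence,
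\[
\delta_x=\sum_\pm\Bigl(\dim R^1\pi_*M^{\pm1}+\dim\bigl(\cL_\pm/\pi_*M^{\pm1}\bigr)\Bigr)\geq0 .
\]
Let $m=|\deg M|_D|$. There is nothing more to prove if $m=0$, so we may assume that $\deg M|_D=-m<0$. Since $R^2\pi_*=0$, the space $R^1\pi_*M$ surjects onto $H^1(D,M|_D)$. The latter has dimension at least $m-1$, because $\chi(\cO_D)=1$. This proves $c_x\geq m$ when $L_x$ is non-trivial.

If $L_x$ is trivial, then $\cL_+$ is invertible and $M=\pi^*\cL_+\otimes\cO(E)$ for an exceptional divisor $E\neq0$. One of $\pm E$ has a negative coefficient. For that sign, every local section of $\pi_*M^{\pm1}$ vanishes at $x$ as a section of $\cL_\pm$. So $\cL_\pm/\pi_*M^{\pm1}\neq0$, and again $c_x\geq m$.
\end{proof}

The following orbifold will be used to sharpen our main inequality by one.

\begin{example}\label{ex:235}
Let $Z_1$ be the weighted projective plane $\bC P^2(2,3,5)$ with its orientation reversed, and let $L_1=\cO(1)$. The sheaves $\cO(\pm1)$ have no cohomology, so $i^-(Z_1,L_1)=0$ by \eqref{eq:RR}. The function $|z_1|^2+2|z_2|^2+3|z_3|^2$ on $S^5$ descends to a Morse function on $Z_1$. Its critical points are the three singular points, with indices $0$, $2$ and $4$. After creating a cancelling pair of critical points of indices $3$ and $4$, we have a Morse function with no critical point of index one, and with a local maximum at a non-singular point.
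\end{example}

\section{Equivariant Moduli Spaces}\label{sec:three}\label{sec:moduli}

In this section $Z$ is a closed orbifold with $b_1(Z)=b^+(Z)=0$, and $f$ is a Morse function on $Z$ with \emph{no critical point of index one}. By the equivariant Morse lemma, we can choose the metric to be Euclidean near each critical point, in coordinates where $f=\mathrm{const}+\frac12\sum\pm x_j^2$.

Let $L$ be a Hermitian orbifold line bundle. For a unitary connection $A$, define the real $2$-form $F_A$ by $d_A^2=iF_A$. Since $b^+=0$, there is a connection $A_0$ with $F^+_{A_0}=0$. For $\phi\in\Omega^1(L)$ put
\[
\mu(\phi)=i\,\phi\wedge\bar\phi .
\]
This is a real $2$-form, and $\mu(\phi)\wedge\mu(\phi)=0$. Fix $T>0$. We consider pairs $(\alpha,\phi)$, where $\alpha$ is a real $1$-form with $d^*\alpha=0$, such that $A=A_0+i\alpha$ and $\phi$ satisfy
\begin{equation}\label{eq:main}
F_A^+=\mu(\phi)^+,\qquad d_A^-\phi=0,\qquad d_A^*\phi+2T\,\iota_{\nabla f}\phi=0 .
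\end{equation}
The circle acts on the solutions by scalar multiplication on $\phi$. Solutions of class $L^2_3$ are smooth, by elliptic regularity.

Two identities hold for all $A$ and $\phi$. The first is Stokes' theorem for $\phi\wedge\overline{d_A\phi}$, and the second is the Bochner formula:
\begin{gather}
\|d_A^-\phi\|^2-\|d_A^+\phi\|^2=\int F_A\wedge\mu(\phi),\label{eq:stokes}\\
\|d_A\phi\|^2+\|d_A^*\phi\|^2=\|\nabla_A\phi\|^2+\int\Ric(\phi,\bar\phi)+\int\la F_A,\mu(\phi)\ra.\label{eq:bochner}
\end{gather}
The last term of \eqref{eq:bochner} arises as $\sum_{j,k}([\nabla_k,\nabla_j]\phi_k)\bar\phi_j$, with $[\nabla_k,\nabla_j]=iF_{kj}$ on $L$.

\begin{proposition}\label{prop:compact}
If $T$ is large enough, the set of solutions of \eqref{eq:main} is compact in the $C^\infty$ topology.
\end{proposition}

\begin{proof}
Let $(\alpha,\phi)$ be a solution. The constants below may depend on $T$, but not on the solution.

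\smallskip\noindent\emph{Step 1: an energy identity.}
The form $G=F_A-\mu(\phi)$ is anti-self-dual. Using $\mu\wedge\mu=0$ and \eqref{eq:stokes}, we get
\[
-\|G\|^2=\int G\wedge G=\int F_A\wedge F_A+2\|d_A\phi\|^2 .
\]
Therefore
\begin{equation}\label{eq:energy}
\|G\|^2+2\|d_A\phi\|^2=-4\pi^2c_1(L)^2 .
\end{equation}

\smallskip\noindent\emph{Step 2: an $L^2$ bound.}
Put $\psi=e^{-Tf}\phi$. Then
\[
(d_A+T\,df\wedge)\psi=e^{-Tf}d_A\phi,\qquad (d_A^*+T\iota_{\nabla f})\psi=0 .
\]
Witten's deformation \cite{Witten} of the formula \eqref{eq:bochner} gives
\begin{multline*}
\|e^{-Tf}d_A\phi\|^2=\|\nabla_A\psi\|^2+\int(\Ric+2T\Hess f)(\psi,\bar\psi)\\
+\int\bigl(T^2|df|^2-T\tr\Hess f\bigr)|\psi|^2+\int\la F_A,\mu(\psi)\ra .
\end{multline*}
The last integrand is $e^{-2Tf}\la G+\mu(\phi),\mu(\phi)\ra\geq-\frac14e^{-2Tf}|G|^2$.

Let $\xi$ be the vector field $\frac34\sum x_j\bd_j$ near each critical point, cut off radially inside the Morse chart. Then $|\xi|\leq\frac34|df|$ everywhere, and $\dv\xi=3$ at the critical points. Put $u=|\psi|$. Kato's inequality, and the expansion of $\|du+Tu\,\xi^\flat\|^2\geq0$, give
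\[
\|\nabla_A\psi\|^2\geq\|du\|^2\geq\int\bigl(T\dv\xi-T^2|\xi|^2\bigr)u^2 .
\]
Let $\lambda$ and $\rho$ be the least eigenvalues of $\Hess f$ and $\Ric$, and put $\eta=\dv\xi+2\lambda-\tr\Hess f$. Combining these estimates, we obtain
\[
\int\Bigl(\tfrac7{16}T^2|df|^2+T\eta+\rho\Bigr)u^2\leq\|e^{-Tf}d_A\phi\|^2+\tfrac14\|e^{-Tf}G\|^2 .
\]
At a critical point of index $0,2,3,4$ the continuous function $\eta$ equals $1,1,3,5$ respectively. (At a point of index one it would equal $-1$.) So $\eta\geq\frac12$ near the critical set, while $|df|$ is bounded below elsewhere. For large $T$ the bracket is therefore at least $1$ everywhere. Fix such a $T$. By \eqref{eq:energy}, $\|\phi\|_{L^2}$ is bounded.

\smallskip\noindent\emph{Step 3: higher bounds.}
Adding \eqref{eq:stokes} to \eqref{eq:bochner} and polarizing gives the operator identity
\[
2d_A^*d_A^-+d_Ad_A^*=\nabla_A^*\nabla_A+\Ric+\mathfrak F_A .
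\]
Here $\mathfrak F_A$ is the bundle endomorphism with $\la\mathfrak F_A\phi,\phi\ra=2\la F_A^+,\mu(\phi)^+\ra$. For our solution this quantity is non-negative. Moreover $d_A^-\phi=0$, and $|d_Ad_A^*\phi|\leq C(|\phi|+|\nabla_A\phi|)$ by the third equation. Hence
\[
\tfrac12d^*d|\phi|^2=\operatorname{Re}\la\nabla_A^*\nabla_A\phi,\phi\ra-|\nabla_A\phi|^2\leq C'|\phi|^2 .
\]
The mean value inequality, applied in orbifold charts, now bounds $\sup|\phi|$ in terms of $\|\phi\|_{L^2}$. Since $d^+\alpha=\mu(\phi)^+$, $d^*\alpha=0$ and $b_1=0$, the form $\alpha$ is bounded in $L^p_1$ for every finite $p$. Elliptic bootstrapping in \eqref{eq:main} then bounds all derivatives of $\alpha$ and $\phi$.
\end{proof}

As in the Yang--Mills case, we now examine the link of the reducible solution.

\begin{theorem}\label{thm:index}
Let $Z$ be a closed orbifold with $b_1=b^+=0$ which has a Morse function with no critical point of index one. Then $i^-(Z,L)\leq0$ for every orbifold line bundle $L$.
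\end{theorem}

\begin{proof}
The equations \eqref{eq:main} define a smooth $S^1$-equivariant map $\Phi$ of Hilbert spaces, from the pairs $(\alpha,\phi)$ of class $L^2_3$ to the $L^2_2$ completion of $\Omega^+\oplus\Omega^-(L)\oplus\Omega^0(L)$. It is the sum of a linear Fredholm map $d^+\oplus D$ and a compact quadratic map, so it is proper on closed bounded sets. The operator $D$ is complex linear, of index $j=i^-(Z,L)$. The operator $d^+$ is an isomorphism on coclosed forms, because $b_1=b^+=0$. In particular the origin is the only solution with $\phi=0$, and the circle acts freely on all the others.

Suppose that $j>0$. By Proposition \ref{prop:compact} there is a closed ball $B$ about the origin containing all solutions in its interior, and $|\Phi|$ is bounded away from zero on $\bd B$. Add to $D$ a small complex linear map of finite rank that makes it surjective. Near the origin the zero set is then equivariantly diffeomorphic to a ball in $\bC^j$. The rest of the zero set in $B$ is compact and lies in the free part of the action. So a further small equivariant perturbation of finite rank, supported in the free part, makes it transverse. These perturbations create no zeros on $\bd B$.

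Remove a small open ball about the origin from the zero set in $B$, and divide by $S^1$. We get a compact manifold with boundary $\bC P^{j-1}$, over which the Hopf bundle extends. This is impossible, since $w_2^{\,j-1}$ of the Hopf bundle is non-zero on the fundamental class of $\bC P^{j-1}$.
\end{proof}

We say that a closed orbifold $Z$ is \emph{admissible} if
\begin{itemize}
\item $Z^0$ is simply connected and $b^+(Z)=0$, and
\item $Z$ has a Morse function with no critical point of index one, and with a local minimum at a non-singular point.
\end{itemize}

\begin{corollary}\label{cor:index}
If $Z$ is admissible, then $i^-(Z,L)\leq-1$ for every $L$.
\end{corollary}

\begin{proof}
Form $Z_1\#Z$ by removing balls about the non-singular local maximum of Example \ref{ex:235} and the non-singular local minimum in $Z$. After adding a constant to one of them, the two Morse functions glue along a level sphere without new critical points. So Theorem \ref{thm:index} applies to $Z_1\#Z$. By \eqref{eq:kawasaki},
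\[
0\geq i^-(Z_1\#Z,L_1\#L)=i^-(Z_1,L_1)+i^-(Z,L)+1=i^-(Z,L)+1.\qedhere
\]
\end{proof}

If $Z$ is admissible, then $\wh Z$ is a smooth, closed, simply connected, negative definite $4$-manifold. By Donaldson's theorem \cite{Donaldson} we may identify $H_2(\wh Z;\bZ)$ with $\bZ^N$, so that the intersection form is minus the standard inner product. For $w\in\bZ^N$ with coordinates $w_e$, put
\[
q(w)=\sum_{e=1}^N\lfloor w_e^2/4\rfloor .
\]
The next result is our restriction on the plumbing spheres.

\begin{theorem}\label{thm:spheres}
Let $Z$ be admissible. For each singular point $x$, let $w^x\in\bZ^N$ be either zero or, up to sign, the class of a connected union of spheres of the chain in $P_x$. Then
\[
q\Bigl(\sum_xw^x\Bigr)\leq b_2(Z).
\]
\end{theorem}

\begin{proof}
Put $w=\sum_xw^x$, and define $v\in\bZ^N$ by $v_e=\lfloor w_e/2\rfloor$. Then $v\cdot w-|v|^2=q(w)$. Let $\wh L$ be the line bundle with $c_1(\wh L)$ Poincar\'e dual to $v$. By \eqref{eq:kawasaki} we have $i^+(\wh Z,\wh L)=|v|^2-1$. Since $\chi(Z)=2+b_2(Z)$, equation \eqref{eq:sum} and Lemma \ref{lem:local} give
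\[
i^-(Z,L)=\sum_xc_x-|v|^2-1-b_2(Z)\geq q(w)-1-b_2(Z).
\]
Now apply Corollary \ref{cor:index}.
\end{proof}

\section{Configurations of Plumbing Spheres}\label{sec:lattice}

This section is purely combinatorial. A \emph{chain} is a sublattice $\Lambda\subset\bZ^N$ with a basis of \emph{vertices} $u_1,\dots,u_\ell$, such that $|u_k|^2\geq2$, $u_k\cdot u_{k+1}=-1$, and all other products vanish. A chain contains no unit vector. Put
\[
x_t=u_1+\dots+u_t\quad(0\leq t\leq\ell),\qquad s=x_\ell .
\]
We call $s$ the \emph{sum} of the chain, and the vectors $x_t-x_{t'}$ its \emph{intervals}. The \emph{support} $\supp\Lambda$ is the set of coordinates at which some vertex is non-zero.

Let $\cC$ be a family of pairwise orthogonal chains. Two of them are \emph{adjacent} if their supports meet, and this makes $\cC$ into a graph. The \emph{corank} of $\cC$ is the number of coordinates in the union of the supports, minus the sum of the ranks. We call $\cC$ \emph{primitive} if its chains span a direct summand of $\bZ^N$. Every non-empty subfamily of a primitive family is primitive, and has positive corank because it spans no unit vector. Finally, let $\omega(\cC)$ be the maximum of $q(w)$, where $w$ is a sum of one interval (possibly zero) from each chain.

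Note that $q(w)=\frac14(|w|^2-o(w))$, where $o(w)$ is the number of odd coordinates of $w$. So for pairwise orthogonal vectors $w^1,\dots,w^n$,
\begin{equation}\label{eq:q}
q\Bigl(\sum_iw^i\Bigr)=\sum_iq(w^i)+\frac12\sum_e\lfloor m_e/2\rfloor,
\end{equation}
where $m_e$ is the number of $i$ for which $w^i_e$ is odd. In particular $\omega$ is \emph{superadditive}: $\omega(\cC\sqcup\cC')\geq\omega(\cC)+\omega(\cC')$.

\begin{lemma}\label{lem:small}
Let $\cC$ be a connected family.
\begin{enumerate}
\item If $\cC$ has three chains, then $\omega(\cC)\geq2$.
\item If $\cC=\{\Lambda_0,\dots,\Lambda_3\}$, where $\Lambda_1$ is adjacent to $\Lambda_0$ and $\Lambda_2$, and $\Lambda_3$ is adjacent only to $\Lambda_0$, then $\omega(\cC)\geq3$.
\end{enumerate}
\end{lemma}

\begin{proof}
First observe that if $e,e'\in\supp\Lambda$, then some interval of $\Lambda$ is non-zero at both $e$ and $e'$. Indeed, $t\mapsto(x_t)_e$ and $t\mapsto(x_t)_{e'}$ are non-constant, and two non-constant functions on a set always separate a common pair of points.

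(1) If some coordinate lies in all three supports, choose intervals that are positive there. Their sum has an entry $\geq3$. Otherwise one chain shares a coordinate $e$ with just the second chain, and a coordinate $e'$ with just the third. Choose an interval of it that is non-zero at $e$ and $e'$, and intervals of the other two with matching signs. The sum has two entries of absolute value $\geq2$.

(2) Let $e$ lie in the supports of $\Lambda_3$ and $\Lambda_0$, and hence in no other. If some $e'$ lies in the supports of $\Lambda_0$, $\Lambda_1$ and $\Lambda_2$, the same construction gives entries of absolute value $\geq2$ at $e$ and $\geq3$ at $e'$. Otherwise choose $e'$ shared by $\Lambda_0,\Lambda_1$, and $e''$ shared by $\Lambda_1,\Lambda_2$. Each of $e,e',e''$ lies in exactly two supports. Choose an interval of $\Lambda_0$ that is non-zero at $e$ and $e'$, and one of $\Lambda_1$ that is non-zero at $e'$ and $e''$, with matching signs at $e'$. Add intervals of $\Lambda_3$ and $\Lambda_2$ with matching signs at $e$ and $e''$. The sum has three entries of absolute value $\geq2$.
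\end{proof}

\begin{lemma}\label{lem:star}
Suppose that $\cC$ consists of a chain $\Lambda$ and $r$ chains adjacent to it, no two of which are adjacent to each other. Then $\omega(\cC)\geq r$.
\end{lemma}

\begin{proof}
We need an elementary fact, whose proof is the elimination procedure used for linear equations over $\bF_2$ in \cite{CGJKR}. Identify subsets $J$ of a $d$-element set with points of $\bF_2^d$.

\smallskip\noindent\emph{If $E\colon\bF_2^d\to\bZ$ is an integer combination of characters with mean value $m$, then $E(J)\geq m+|J|$ for some $J$.}

\smallskip
If $E$ is constant, take $J=\emptyset$. Otherwise some non-trivial character $\kappa$ has a coefficient $c\neq0$. On the affine hyperplane where $c\kappa>0$, one coordinate is an affine function of the other $d-1$. In those coordinates $E$ is again an integer combination of characters, now with mean $m+|c|\geq m+1$. The fact follows by induction on $d$.

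Choose a vertex $y^i$ of the $i$th adjacent chain whose support meets $\supp\Lambda$, and put $y=\sum y^i$. The $y^i$ have disjoint supports and are orthogonal to $\Lambda$. Let $s$ be the sum of $\Lambda$. We will show that $q(s+y)\geq r$.

For $J=\{t_1<\dots<t_k\}\subset\{1,\dots,\ell-1\}$, put
\[
w^J=(-1)^ks+2(x_{t_1}-x_{t_2}+x_{t_3}-\cdots).
\]
This is the sum $\sum\pm u_t$ in which the sign changes after each element of $J$. So $w^J\equiv s\pmod2$ and $|w^J|^2=|s|^2+4|J|$, and hence
\begin{equation}\label{eq:flip}
q(s+y)=q(w^J+y)-|J|\geq\sum_iq(p^i+y^i)-|J|,
\end{equation}
where $p^i$ is the restriction of $w^J$ to $\supp y^i$. Since $p^i\cdot y^i=0$ and $o(p^i+y^i)\leq|y^i|^2$, we have $q(p^i+y^i)\geq|p^i|^2/4$.

If $s$ has an odd entry on $\supp y^i$, then $p^i\neq0$, so $q(p^i+y^i)\geq1$ for every $J$. Call the remaining indices $i$ \emph{even}. For these, $p^i$ has even entries. If $p^i\neq0$, then orthogonality to $y^i$ forces two non-zero entries, so $q(p^i+y^i)\geq2$.

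For even $i$, pick $e\in\supp y^i\cap\supp\Lambda$. The integers $s_e/2$ and $(x_t)_e$, for $0<t<\ell$, are not all zero. Let $g$ be their greatest common divisor. Then
\[
\lambda_i(J)=w^J_e/2g\bmod2
\]
is an affine function on $\bF_2^{\ell-1}$ that is not identically zero, and $q(p^i+y^i)\geq1-(-1)^{\lambda_i(J)}$. The function $E=-\sum_{i\text{ even}}(-1)^{\lambda_i}$ has non-negative mean, so $E(J)\geq|J|$ for some $J$. For this $J$, \eqref{eq:flip} gives $q(s+y)\geq r+E(J)-|J|\geq r$.
\end{proof}

\begin{proposition}\label{prop:half}
If $\cC$ consists of $n$ chains, each adjacent to another, then $\omega(\cC)\geq n/2$.
\end{proposition}

\begin{proof}
A graph without isolated vertices has a spanning subgraph whose components are stars with at least one leaf: take a minimal set of edges covering the vertices. Choose such a subgraph with as many components as possible. In a star with three or more leaves no two leaves are adjacent, since they could be split off as a new component. By Lemmas \ref{lem:small}(1) and \ref{lem:star}, a star with $r$ leaves has $\omega\geq r\geq(r+1)/2$. Now use superadditivity.
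\end{proof}

To get the sharp bound we must improve on this in one case.

\begin{proposition}\label{prop:four}
If $\cC$ is a connected, primitive family of four chains with corank one, then $\omega(\cC)\geq3$.
\end{proposition}

\begin{proof}
Suppose that $\omega(\cC)\leq2$. Let $\Lambda_1,\dots,\Lambda_4$ be the chains and $s^1,\dots,s^4$ their sums.

\smallskip\noindent\emph{Step 1: the structure of each chain.}
If deleting one chain disconnected the graph, then Lemma \ref{lem:small}(2) or Lemma \ref{lem:star} would give $\omega(\cC)\geq3$. So any three of the chains are connected. By Lemma \ref{lem:small}(1) and superadditivity, $q(s^j)=0$ for all $j$. That is, the entries of $s^j$ are $0$ and $\pm1$.

Let $x=x_t$, with $0<t<\ell$, be a \emph{partial sum} of $\Lambda_j$. Then $x\cdot(s^j-x)=-1$, so
\[
\sum_ex_e(x_e-s^j_e)=1 .
\]
Every term is non-negative, and the terms with $s^j_e\neq0$ are even. Hence $x$ has exactly one non-zero coordinate $h(x)$ outside $\supp s^j$, and its entry there is $\pm1$.

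The lattice $\Lambda_j$ is spanned by $s^j$ and the partial sums. So a vector orthogonal to $\Lambda_j$ that vanishes on $\supp s^j$ vanishes on all of $\supp\Lambda_j$. Now let $\Lambda_i$ and $\Lambda_j$ be adjacent. Applying this remark to a vertex of $\Lambda_i$ shows that $\supp s^j$ meets $\supp\Lambda_i$. Applying it to $s^j$ and the chain $\Lambda_i$ then shows that $\supp s^j$ meets $\supp s^i$.

\smallskip\noindent\emph{Step 2: the shared coordinates.}
Call a coordinate \emph{shared} if it lies in at least two of the sets $\supp s^j$. By \eqref{eq:q} there are at most four shared coordinates. The restrictions $\tau_j$ of the $s^j$ to these coordinates are pairwise orthogonal, and are non-zero by Step 1. So there are exactly four shared coordinates, and $\tau_1,\dots,\tau_4$ is an orthogonal basis of $\bQ^4$.

Each $\tau_j$ overlaps another, so $2\leq|\tau_j|^2\leq4$. No two $\tau_j$ of norm $2$ have the same support. Otherwise the remaining two would vanish on that support, and the graph would be disconnected.

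\smallskip\noindent\emph{Step 3: the other coordinates.}
Let $x$ be a partial sum of $\Lambda_j$, and let $x'$ be its restriction to the shared coordinates. Suppose that $h(x)$ is not shared, but lies in $\supp s^i$ for some $i\neq j$. Since $x$ is orthogonal to the other three sums, we get $x'\cdot\tau_i=\pm1$, and $x'\cdot\tau_k=0$ for $k\neq i,j$. Thus the integer vector $x'$ equals $a\tau_j+b\tau_i$, with $b=\pm1/|\tau_i|^2$.

If $\tau_i$ and $\tau_j$ have different supports, a coordinate lying in only one of them shows that $b\in\bZ$ or $a\in\bZ$. In both cases $b\in\bZ$, which is false. If the supports are equal, orthogonality gives $a\pm b\in\bZ$. Then $2b\in\bZ$ and $|\tau_i|^2=2$, contrary to Step 2.

So this does not happen, and $x'\cdot\tau_i=0$ for all $i\neq j$. Hence $x'$ is a multiple of $\tau_j$. In particular $h(x)$ is not shared either, so it lies in none of the sets $\supp s^i$. If partial sums $x,y$ of two different chains had $h(x)=h(y)$, we would get $x\cdot y=\pm1$, which is impossible. Therefore the sets $Q_j$ of non-shared coordinates in $\supp\Lambda_j$ are pairwise disjoint, and
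\[
\Lambda_j\subset\bQ\tau_j\oplus\bQ^{Q_j}.
\]

\smallskip\noindent\emph{Step 4: primitivity.}
Since the corank is one, $\Lambda_j$ spans this subspace for three values of $j$, say $j=1,2,3$. By primitivity $\tau_j\in\Lambda_j$ for these $j$. Each $\tau_j$ is indivisible, so $\tau_1,\tau_2,\tau_3$ span a direct summand of $\bigoplus\Lambda_j$, and hence of $\bZ^4$. A direct summand of a unimodular definite lattice has the same determinant as its orthogonal complement, which here is $\bZ\tau_4$. This gives
\[
8\leq|\tau_1|^2|\tau_2|^2|\tau_3|^2=|\tau_4|^2\leq4,
\]
a contradiction.
\end{proof}

\section{The Proof of Theorem A}\label{sec:proof}

We first combine the last two sections.

\begin{proposition}\label{prop:orbifold}
Let $Z$ be an admissible orbifold with $n\geq1$ singular points, and let $b=b_2(Z)$. Then $n\leq3b-1$. If $b=2$ then $n\leq4$, and if in addition $H_2(Z^0;\bZ)$ contains a class of square $-1$, then $n\leq3$.
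\end{proposition}

\begin{proof}
The lattices $H_2(P_x)\subset H_2(\wh Z)=\bZ^N$ form a family $\cC$ of $n$ pairwise orthogonal chains, of total rank $N-b$. The quotient of $\bZ^N$ by their sum embeds in $H_2(\wh Z,\bigcup P_x)\cong H^2(Z^0)$, which is torsion-free. So $\cC$ is primitive. The coranks of the components of $\cC$ are positive, and their sum is at most $b$. By Theorem \ref{thm:spheres}, $\omega(\cC)\leq b$.

Let $n_0$ be the number of isolated chains. If $n_0=n$, then $n\leq b$. Otherwise $n_0\leq b-1$, and $n-n_0\leq2b$ by Proposition \ref{prop:half}. In both cases $n\leq3b-1$.

Suppose that $b=2$ and $n=5$. Then $n_0=1$, and the other four chains form a component of corank one. This contradicts Proposition \ref{prop:four}.

Finally, suppose that $b=2$ and $n=4$. A class of square $-1$ in $H_2(Z^0)$ is a unit vector orthogonal to all the chains. Its coordinate lies in none of their supports, so $\cC$ is connected of corank one. Again this contradicts Proposition \ref{prop:four}.
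\end{proof}

We deduce Theorem A from a statement about links.

\begin{theorem}\label{thm:links}
Let $Y$ be a negatively oriented Seifert fibred space over $S^2$ with $n$ exceptional fibres. Suppose that $Y$ is integral surgery on a $k$-component link in $S^3$ with positive definite linking matrix. Then $n\leq3k+2$. If $k=1$ then $n\leq4$, and if in addition the framing is $1$, then $n\leq3$.
\end{theorem}

\begin{proof}
We may assume that $n\geq1$. Let $X$ be the trace of the surgery, and let $C$ be the mapping cylinder of the Seifert fibration. Put
\[
Z=(-X)\cup_YC,\qquad\text{so that}\qquad\wh Z=(-X)\cup_YM(\Gamma).
\]
Both pieces of $Z$ are negative definite and $Y$ is a rational homology sphere. So $b^+(Z)=0$ and $b_2(Z)=k+1$. The manifold $X$ is simply connected, and $\pi_1(Y)\to\pi_1(C^0)$ is onto. Hence $Z^0$ is simply connected.

The trace $X$ has a Morse function with one minimum and $k$ critical points of index two, which takes its maximum value along the boundary. Let $g$ be a positive Morse function on the base orbifold, let $\pi$ be the projection of the disk bundle $C$, and let $|z|$ be the fibre norm. The function $(1-|z|^2)\,g\circ\pi$ vanishes on $\bd C$ and increases inwards. Its critical points are those of $g$ on the zero section, with the index raised by two. These two functions glue to a Morse function on $Z$ with no critical point of index one, and its minimum is non-singular.

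So $Z$ is admissible, with $n$ singular points. If $k=1$ and the framing is $1$, then $H_2(-X)$ is generated by a class of square $-1$. Now apply Proposition \ref{prop:orbifold}.
\end{proof}

\begin{proof}[Proof of Theorem A]
We may assume that $S^3_r(K)$ has at least four exceptional fibres. It then contains an essential vertical torus and is Haken. Boyer and Zhang proved that if a surgery on a knot in $S^3$ is a Haken Seifert fibred space, then the slope is an integer (see \cite[Corollary J]{BZ94} and \cite{BZ98}). So Theorem \ref{thm:links} applies with $k=1$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The hypothesis is unchanged by mirroring, so we may assume that the slope $r$ is positive. Wu \cite{Wu}, extending work of Ozsv\'ath and Szab\'o \cite{OS}, proved the following (see also \cite{Gainullin}). If $r>0$ and $S^3_r(K)$ is a positively oriented Seifert fibred space, then all $t_i(K)\geq0$ and $\deg\Delta_K=g(K)$. Our surgery is therefore negatively oriented, and Theorem A applies.

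For the last statement, use $\frac12\Delta_K''(1)=t_0+2\sum_{i>0}t_i$. If this is not positive, then either some $t_i$ is negative or $\Delta_K=1$.
\end{proof}

\begin{example}\label{ex:sharp}
Let $K=T_{a,b}\#T_{c,d}$ be a sum of two non-trivial positive torus knots. Then $S^3_{ab+cd}(K)$ is the union of the two torus knot exteriors, glued so that fibres and meridians match (see \cite{KT}). It has four exceptional fibres and Euler number $-1/ab-1/cd<0$. So the bound four is attained. The bound three is attained by $+1$ surgery on the figure-eight knot, which is $\Sigma(2,3,7)$.
\end{example}

\begin{example}
We illustrate the argument in a case where Donaldson's theorem alone gives no obstruction. The plumbing for $\Sigma(2,3,7,43)$ has a central sphere of square $-1$, and four legs consisting of single spheres of squares $-2,-3,-7,-43$. Its form is diagonal. The central sphere is $(-1,0,0,0,0)$, and the legs are
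\[
(1,-1,0,0,0),\quad(1,1,-1,0,0),\quad(1,1,2,-1,0),\quad(1,1,2,6,-1).
\]
Their sum is $w=(4,2,3,5,-1)$, and $q(w)=13$. A diagonal basis is unique up to order and signs. So by Theorem \ref{thm:spheres}, an integral surgery description of $\Sigma(2,3,7,43)$ with positive definite linking matrix needs at least twelve components.

Theorem \ref{thm:spheres} also gives information when there are three exceptional fibres. In the diagonal basis for $\Sigma(3,5,8)$ computed in \cite[Section 4]{AH21}, the spheres of the legs add up to $(-3,-2,-1,1,0)$, so $q=3$. Hence $\Sigma(3,5,8)$ is not $+1$ surgery on a knot.
\end{example}

\begin{question}
Does every admissible orbifold $Z$ have at most $2b_2(Z)$ singular points?
\end{question}

By Proposition \ref{prop:orbifold} the answer is yes for $b_2\leq2$. The orbifold $Z_1$ of Example \ref{ex:235} has three singular points and $b_2=1$, so the condition that the minimum is non-singular cannot be dropped.

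\section{Connected Sums of Lens Spaces}\label{sec:lens}

For a connected sum of lens spaces, the star-shaped plumbing is replaced by a disjoint union of linear plumbings.

\begin{proof}[Proof of Theorem B]
After mirroring the link, we may assume that the trace $X$ is negative definite. Attach $n-1$ three-handles to $X$ along the connected sum spheres, so that the boundary becomes a disjoint union of $n$ lens spaces. Cone off each of them. The result is a closed orbifold $Z$ with $n$ singular points, such that $Z^0$ is simply connected, $b^+(Z)=0$ and $b_2(Z)=k$.

The handle decomposition gives a Morse function on $Z$ with a non-singular minimum, with critical points of indices two and three, and with a local maximum at each cone point. So $Z$ is admissible, and the result follows from Proposition \ref{prop:orbifold}.
\end{proof}

\begin{example}
Surgery with slope $ab$ on a non-trivial positive torus knot $T_{a,b}$ is a connected sum of two lens spaces, of orders $a$ and $b$ \cite{Moser}. A split union of $k$ such knots has a positive definite linking matrix, and produces $2k$ summands. So Theorem B is sharp for $k=1$ and $k=2$. For larger $k$, the largest possible number of summands lies between $2k$ and $3k-1$.
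\end{example}

\end{document}
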